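# Estimation of the Schatten norms of a matrix in many passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $n\times n$ matrix is presented as a stream of additive updates, which may be read $t$ times. We prove that estimating its nuclear norm within any fixed factor requires $n^2/(t\log n)^{O(1)}$ bits of memory. The same bound holds for every Schatten norm whose exponent is finite and not an even integer, and for the number of linear measurements made in $t$ adaptive rounds. Thus $n^{o(1)}$ passes give no polynomial saving over storing the matrix. The proof follows the sums of principal minors of an Itô process which represents what has been observed.

## 1. Introduction

Large matrices are often accumulated from many small contributions, and one would like to know something about their singular values $s_i(A)$ without storing them. The usual summaries are the Schatten norms $\|A\|_p=(\sum_i s_i(A)^p)^{1/p}$, which are quasi-norms when $p<1$. The nuclear norm $\|A\|_1$ is the standard convex substitute for the rank.

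Reading the data several times can help a great deal. When $p$ is an even integer, $p/2$ passes and $O(n)$ words suffice; see [4] for sharper results. The power method gives the operator norm in $O(\log n)$ passes, again with $O(n)$ words. We ask whether anything similar is possible for the other exponents.

A randomized procedure is a *$D$-approximation* if, for each input, its output lies in $[\|A\|_p/D,\,D\|A\|_p]$ with probability at least $2/3$. We consider two observation schemes.

* A *$t$-pass algorithm* has $S$ bits of memory and a free random seed. It reads $t$ times a stream of updates $A_{ij}\leftarrow A_{ij}\pm1$, starting from $A=0$.
* A *$t$-round sketch* evaluates exactly a total of $k$ linear forms of the real matrix $A$. The forms used in a round may depend on the results of earlier rounds.

For fixed $D$, fixed $p\in(0,\infty)\setminus2\mathbf N$ and large $n$, Theorems 7 and 10 give
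$$
k\ge \frac{n^2}{(t\log n)^{c_p}},\qquad S\ge \frac{n^2}{(t\log n)^{c_p}}\qquad\text{for all }t\ge1. \tag{1}
$$
Consequently, for $0<p\le\infty$, a constant-factor approximation with $n^{o(1)}$ passes and $n^{2-\Omega(1)}$ bits exists exactly when $p$ is even or infinite. Some comments will place this result.

(1) The sketching of these norms was studied systematically by Li, Nguyen and Woodruff [12]. The closest result is due to Yang [18], who obtained the lower bound $n^2/\operatorname{polylog}n$ for one round and for one pass. For several passes and a fixed accuracy, the lower bounds known to us are at most linear in $n$, up to logarithms; see [2, 4].

(2) Kacham and Woodruff [9] showed that recovering a planted low-rank matrix with $n^{2-\Omega(1)}$ linear measurements takes $\Omega(\log n/\log\log n)$ rounds. That problem becomes easy after $O(\log n)$ rounds. Lower bounds for spectral estimation from matrix–vector products, such as [13], concern a more restricted kind of observation.

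(3) Our use of determinants resembles an idea of Jacod, Lejay and Talay [7]. To estimate the Brownian dimension of an Itô process, they trade eigenvalues for the sums $\det(r;\cdot)$ of principal minors. These sums still detect the rank, and their Gaussian expectations can be computed exactly. The same sums appear here in the proof of an impossibility result. What a sketch has seen of a Gaussian matrix is encoded by a complex Itô process $Z$ of small Brownian dimension. The eigenvalues of $Z$ are unstable, but the variables $\det(r;Z)$ are martingales, and they determine the likelihood ratios of our problem.

(4) Several tools come from elsewhere. Characteristic polynomials control the spectra of non-normal random matrices in [3], and likelihood ratios of spiked models are expressed through determinants in [16]. Priors with matching moments go back to [10] and are used for Schatten norms in [18]. The variational argument in Section 4 is of the kind used in [15]. Section 6 follows the Fourier approach to one-pass algorithms of [6, 8]. A reduction for several passes, which needs extremely long streams, is given in [1].

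Section 2 explains the choice of the hard input, and Section 3 gathers preliminaries. The main estimate is in Section 4. It is applied to sketches in Section 5 and to streams in Section 6.

## 2. Two instructive approaches

This section is for orientation and is not used in the proofs.

First, some polynomial dependence on $t$ is to be expected in (1). Take $p=1$ and use deflation, as in [14]. If $Q$ projects on the images under $A$ of $2r$ Gaussian vectors, then $B=(I-Q)A$ has operator norm $O(\|A\|_1/r)$, by [5, Theorem 10.6]. Two rounds give $QA$, and $\|QA\|_1+\|B\|_1$ is within a factor 2 of $\|A\|_1$. Randomized trace estimation with a polynomial of degree $t$ evaluates $\|B\|_1$ with bias $O(n\|A\|_1/rt)$. Taking $r$ of order $n/t$ leads to $O(n^2/t)$ measurements in $O(t)$ rounds, for $\log n\le t\le\sqrt n$.

Second, one may try to prove a lower bound by changing the eigenvalues one at a time, each change being hidden by Gaussian noise. The noise must be weak, so as not to dominate the norm. But an eigenvalue well above the noise is found by the power method in $O(\log n)$ rounds. We therefore use a strong noise of small rank. It contributes little to the norm, and the eigenvalue to be changed lies in the middle of its spectrum.

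## 3. Algebraic and Gaussian preliminaries

We write $\mathcal S_m$ for the real symmetric $m\times m$ matrices, with $\langle X,Y\rangle=\operatorname{tr}XY$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $[\xi]_q$ is the $L^q$ norm of a random variable. The transpose $X^T$ involves no conjugation. Unless stated otherwise, $C$ and $c$ are positive absolute constants.

Let $N,\tilde N$ be independent centered Gaussian elements of $\mathcal S_m$ whose covariance is $2/m$ times the identity. Their off-diagonal entries have variance $1/m$, and $\mathbf E N^2=(1+1/m)I$.

As in [7], $\det(r;\Theta)$ is the sum of the principal minors of order $r$, so that
$$
\chi_\Theta(z):=\det(I-z\Theta)=\sum_{r=0}^m(-z)^r\det(r;\Theta).
$$
If $z_1,z_2$ are the roots of $z^2-xz+y$, we expand near $x=y=0$:
$$
\big(\chi_\Theta(z_1)\chi_\Theta(z_2)\big)^{-1/2}=\det(I-x\Theta+y\Theta^2)^{-1/2}=\sum_{\alpha,\beta\ge0}h_{\alpha\beta}(\Theta)x^\alpha y^\beta. \tag{2}
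$$
Each $h_{\alpha\beta}$ is a polynomial in the $\det(r;\Theta)$, homogeneous of degree $\alpha+2\beta$ in $\Theta$.

**Lemma 1.** *Let $w$ be uniform on the unit sphere of $\mathbf R^m$. There are numbers $c_l\in(0,1]$ such that, as power series in $\Theta$,*
$$
\mathbf E\exp\Big(\frac m2w^T(x\Theta-y\Theta^2)w\Big)=\sum_{\alpha,\beta}c_{\alpha+\beta}\,h_{\alpha\beta}(\Theta)x^\alpha y^\beta .
$$

**Proof.** For a standard Gaussian vector $g$ and small symmetric $B$, we have $\det(I-B)^{-1/2}=\mathbf Ee^{g^TBg/2}$. Write $g=|g|w$ and compare the terms of degree $l$ in $B$. Since $\mathbf E(|g|^2/2)^l=\prod_{i<l}(m/2+i)$, the formula holds with $c_l=\prod_{i<l}(1+2i/m)^{-1}$. $\square$

Next we need two spectra which are hard to tell apart. Suppose that the determinant of a matrix moves while all the other $\det(r;\cdot)$ stay fixed. Each root $y$ of its characteristic polynomial $P$ then moves at a speed proportional to $1/P'(y)$. We use these speeds as weights.

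**Lemma 2.** *Let $p\in(0,\infty)\setminus2\mathbf N$ and $D_1>1$. There is $c=c(p,D_1)>0$ such that, for each integer $K\ge2$, two probability measures $\mu_0,\mu_1$ on $[-1,1]$ have the same moments up to order $K$ and satisfy*
$$
\int|x|^p\,d\mu_1\ge cK^{-p},\qquad \int|x|^p\,d\mu_1\ge D_1\int|x|^p\,d\mu_0 .
$$

**Proof.** Write $p/2=g+b$, with $g$ an integer and $0<b<1$. For small $\tau>0$, let $P$ be the monic polynomial with roots
$$
i\tau^2\ \ (0\le i\le g),\qquad \tau,\qquad 2,\qquad j^2\ \ (1\le j\le K).
$$
Give the root $y$ the weight $\omega_y=(K!)^2/P'(y)$. Lagrange interpolation yields $\sum_y\omega_yy^l=0$ for $0\le l\le K$. So the positive and negative parts of $\sum\omega_y\delta_y$ have the same mass and the same first $K$ moments.

The product $\prod_{j\le K}|1-y/j^2|$ is bounded above and below, uniformly in $K$, for $y\in[0,1/2]\cup\{2\}$. Also,
$$
\prod_{i\le K,\ i\ne j}|j^2-i^2|=\frac{(K+j)!\,(K-j)!}{2j^2}\ge\frac{(K!)^2}{2j^2}.
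$$
Hence, with constants depending only on $p$,
$$
|\omega_{i\tau^2}|\asymp\tau^{-2g-1},\qquad |\omega_\tau|\asymp\tau^{-g-1},\qquad|\omega_2|\le C,\qquad|\omega_{j^2}|\le Cj^{-2g-4}.
$$
In $\sum|\omega_y|y^{p/2}$, the root $\tau$ contributes an amount of order $\tau^{b-1}$. All other roots together contribute $O(\tau^{2b-1}+1)$. Fix $\tau$ so that the ratio exceeds $D_1$; the total mass is then bounded independently of $K$. Normalize both parts and map them by $y\mapsto\pm\sqrt y/K$, with a fair sign. The part containing $\tau$ gives $\mu_1$. $\square$

**Lemma 3.** *Let $P$ be an orthogonal projection of $\mathcal S_m$, let $q\ge2$, and let $X,Y$ be fixed complex matrices.*

(i) *We have $[\|PN\|_F]_q\le C\sqrt{q\operatorname{rank}(P)/m}$ and*
$$
[\|X(PN)Y\|]_q\le C\sqrt{q/m}\,\big(\|X\|_F\|Y\|+\|X\|\|Y\|_F\big).
$$

(ii) *Consider a product of fixed matrices and at most three factors $\Delta=P(N+i\tilde N)$. The $L^q$ norm of its operator norm is at most $C$ times the one obtained with independent copies of $\Delta$.*

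(iii) *If $b=PN$ and $b'$ is an independent copy, then $[\|X(b^2-\mathbf Eb^2)Y\|]_q\le2[\|Xbb'Y\|]_q$.*

**Proof.** Since $PN=\mathbf E(N\mid PN)$, (i) follows from Jensen's inequality, Chevet's inequality and the equivalence of Gaussian moments [11, Chapter 3].

For (ii), condition three independent copies on their sum being $\sqrt3\Delta$. Each equals $\Delta/\sqrt3$ plus a residual. The joint law of the residuals is invariant under multiplication by $e^{i\theta}$, so every non-constant monomial in them has mean zero. Jensen's inequality gives the claim.

For (iii), the conditional mean of $bb'$ given $\bar b=(b+b')/\sqrt2$ is $(\bar b^2-\mathbf Eb^2)/2$. $\square$

We also use the tail bound [17, Theorem 4.1]: a centered Gaussian element $b$ of $\mathcal S_m$ satisfies
$$
\mathbf P(\|b\|\ge x)\le2m\exp\big(-x^2/(2\|\mathbf Eb^2\|)\big). \tag{3}
$$

Finally, let $L(N)$ be square integrable, with Hermite component $L_e$ of degree $e$. Let $\Phi_e$ be the homogeneous part of degree $e$ of
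$$
\Phi(\Theta)=\mathbf E\Big[L(N)\exp\Big(\frac m2\langle\Theta,N\rangle-\frac m4\|\Theta\|_F^2\Big)\Big]. \tag{4}
$$
The formula $\mathrm{He}_e(x)=\mathbf E(x+ig)^e$, with $g$ standard normal, gives
$$
L_e(N)=\mathbf E\big(\Phi_e(N+i\tilde N)\mid N\big),\qquad\mathbf E|\Phi_e(N+i\tilde N)|^2=2^e\,\mathbf EL_e^2. \tag{5}
$$
The variables $\Phi_e(N+i\tilde N)$ are orthogonal.

## 4. An estimate for the determinants of the observed matrix

***Hypothesis (H).*** The integers $t,u,k,m$ satisfy
$$
u\ge\max(t,\log m,u_0),\qquad m\le k\le m^2u^{-100},
$$
where $u_0$ is a sufficiently large absolute constant.

Put $\eta=\sqrt k/m$, so that $\eta\le u^{-50}$ and $1/m\le\eta^2$.

Apply to $N$ a deterministic $t$-round sketch with at most $k$ measurements. After orthogonalization, round $j$ reveals $P_jN$. Here the $P_j$ are projections with mutually orthogonal ranges, and $P_j$ is determined by the earlier rounds.

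Let $(W_s)_{0\le s\le1}$ be a Brownian motion with independent real and imaginary parts and $W_1=N+i\tilde N$. Define
$$
Z_0=0,\qquad Z_s=Z_{j-1}+\Delta_s,\qquad\Delta_s=P_jW_{s-j+1}\qquad(j-1<s\le j),
$$
and let $(\mathcal F_s)$ be the filtration of $Z$. By induction on $j$, the conditional law of $(I-P_1-\dots-P_j)W$ given $\mathcal F_j$ is that of the same projection of an independent copy of $W$. Thus $Z$ is a continuous Itô process of Brownian dimension at most $2k$. Itô's formula for a holomorphic function of $Z$ has no second-order term, and every holomorphic polynomial $H$ satisfies
$$
H(Z_s)=\mathbf E\big(H(N+i\tilde N)\mid\mathcal F_s\big). \tag{6}
$$
In particular, each $\det(r;Z_s)$ is a martingale. The next theorem controls their generating function slightly beyond the unit disc.

**Theorem 4.** *Under* (H), *with probability at least $1-e^{-2u}$,*
$$
\chi_{Z_t}(z)=\exp\big(-z\operatorname{tr}Z_t+Y(z)\big)\quad\text{with }|Y(z)|\le1,\qquad\text{for all }|z|\le1+\frac1{2t}.
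$$

**Proof.** Put $q=3u$. We discard $O(u^3)$ events, each of probability at most $2e^{-q}$. They come from (3) or from Markov's inequality, usually applied to a conditional $L^q$ bound. Their total probability is less than $e^{-2u}$.

(1) *Products of three factors.* Set $\mathcal N(X)=\max(\|X\|,\|X\|_F/(\eta\sqrt m))$. Conditionally on $\mathcal F_{j-1}$, Lemma 3(i) gives
$$
[\mathcal N(\Delta_j)]_q\le C\sqrt u,\qquad[\|X\Delta_jY\|]_q\le C\sqrt u\,\eta\,\mathcal N(X)\mathcal N(Y)
$$
for $\mathcal F_{j-1}$-measurable $X,Y$. By Lemma 3(ii), we may also take $X$ or $Y$ equal to $\Delta_j$, its $\mathcal N$-norm being replaced by $C\sqrt u$. The corresponding products with $\Delta_s$ are martingales in $s$. Doob's inequality therefore lets us assume that, for all $j$ and $s\in(j-1,j]$,
$$
\mathcal N(Z_s)\le Cu^{3/2},\qquad\|X\Delta_sY\|\le Cu^4\eta\quad\text{for }X,Y\in\{Z_0,\dots,Z_{j-1},Z_s\}. \tag{7}
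$$

(2) *An inequality for the real part.* Fix $j$ and let $P=P_1+\dots+P_j$. Write $Z_j=a+ib$, with $a=PN$ and $b=P\tilde N$. For an orthonormal basis $(S_i)$ of the range of $P$, set
$$
R=\mathbf E(b^2\mid N)=\frac2m\sum_iS_i^2 .
$$
Then $0\preceq R\preceq(1+1/m)I$ and $\operatorname{tr}R\le2\eta^2m$. We claim that
$$
\pm a\preceq(1+Cu\eta)I+R. \tag{8}
$$

For each fixed $w\in\mathbf R^m$, the variable
$$
\ell(w)=\exp\Big(\pm\frac m2w^Taw-\frac m4\|P(ww^T)\|_F^2\Big)
$$
has mean one, as one sees round by round. Let $\pi_x$ be the Gaussian law with mean $x$ and covariance $I/m$. We may assume $\int\ell\,d\pi_0\le e^q$. The variational formula for relative entropy then gives, for all $x$ at once,
$$
\int\log\ell\,d\pi_x\le q+m|x|^2/2 .
$$
Now $\int w^Taw\,d\pi_x=x^Tax+\operatorname{tr}a/m$, and
$$
\begin{aligned}
\int\|P(ww^T)\|_F^2\,d\pi_x&=\sum_i\Big(\Big(x^TS_ix+\frac{\operatorname{tr}S_i}m\Big)^2+\frac{4|S_ix|^2}m+\frac2{m^2}\Big)\\
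&\le2|x|^4+2x^TRx+4\eta^2 .
\end{aligned}
$$
Since $\operatorname{tr}a$ is a conditional expectation of $\operatorname{tr}N$, which has variance 2, we may assume $|\operatorname{tr}a|\le C\sqrt u$. It follows that
$$
\pm x^Tax\le|x|^2+x^TRx+|x|^4+Cu\eta^2.
$$
Taking $|x|^2=\eta$ proves (8).

(3) *Powers of $Z_j$.* Let $\Pi$ project on the eigenspaces of $a^2+R$ with eigenvalue larger than $\eta$, and put $\Pi'=I-\Pi$. By (7), the rank $r$ of $\Pi$ is at most $Cu^3\eta m$. Also, $\|a\Pi'\|\le\sqrt\eta$.

Conditionally on $N$, the matrix $b$ is Gaussian and $\mathbf E(\Pi'b\Pi')^2\preceq\Pi'R\Pi'\preceq\eta I$. From (3) and Lemma 3(i),(iii), we get
$$
\|\Pi'b\Pi'\|\le C\sqrt{u\eta},\qquad\|\Pi b\Pi\|\le C\sqrt{ur/m},\qquad\|\Pi(b^2-R)\Pi\|\le Cu\sqrt{r/m}.
$$
Put $a_0=\Pi a\Pi$, $B=\Pi'b\Pi$, $R_0=B^TB$ and $\varepsilon=Cu^3\sqrt\eta$. In block form,
$$
\|Z_j-Z^\circ\|\le\varepsilon,\qquad\text{where }Z^\circ=\begin{pmatrix}a_0&iB^T\\iB&0\end{pmatrix}.
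$$
Moreover, $R_0=\Pi b^2\Pi-(\Pi b\Pi)^2$. With (8), this gives
$$
0\preceq R_0\preceq(1+\varepsilon)I,\qquad\pm a_0\preceq(1+\varepsilon)I+R_0 .
$$

The Schur complement of the lower block of $I-zZ^\circ$ is $I-za_0+z^2R_0$. For a complex unit vector $x$, the pair $(x^*a_0x,x^*R_0x)$ is within $C\varepsilon$ of the set
$$
\{(\lambda,\mu):0\le\mu\le1,\ |\lambda|\le1+\mu\}.
$$
On this set both roots of $\zeta^2-\lambda\zeta+\mu$ lie in the closed unit disc, so $|1-\lambda z+\mu z^2|\ge(1-|z|)^2$ for $|z|\le1$.

Since $\varepsilon\le Cu^{-22}$, the inverse of the Schur complement has norm at most $Cu^2$ for $|z|\le1-1/u$. The same holds for $(I-zZ^\circ)^{-1}$, because $\|B\|\le2$, and then for $(I-zZ_j)^{-1}$. Cauchy's formula yields
$$
\|Z_j^l\|\le Cu^2\qquad(0\le l\le3u,\ 0\le j\le t). \tag{9}
$$

(4) *Approximate nilpotency.* Let $1\le i\le t$, $1\le l\le3u$ and $Y\in\{Z_0,\dots,Z_i\}$. Then
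$$
Z_i^lY-Z_iZ_{i-1}^{l-1}Y=\sum_{\alpha+\beta=l-2}Z_i^{\alpha+1}\Delta_iZ_{i-1}^\beta Y .
$$
Each term contains one of the triple products in (7). Hence (9) gives
$$
\|Z_i^lY-Z_iZ_{i-1}^{l-1}Y\|\le Cu^{11}\eta. \tag{10}
$$

Fix $j\le t$, and set $\Lambda_i=Z_jZ_{j-1}\cdots Z_i$, with $\Lambda_{j+1}=I$. For $h\le j$, the matrices $\Lambda_{i+1}Z_i^{i-h}Z_h$ go from $\Lambda_h$ to $Z_j^{j-h}Z_h$ as $i$ goes from $h$ to $j$. By (9) and (10),
$$
\|\Lambda_h\|\le Cu^4+Cu^{12}\eta\max_{i>h}\|\Lambda_i\|.
$$
Thus $\|\Lambda_h\|\le Cu^4$ for all $h$.

Similarly, the matrices $\Lambda_{i+1}Z_i^{2i+1}\Lambda_{i+1}^T$ go from $0$ to $Z_j^{2j+1}$ as $i$ goes from $0$ to $j$. Their differences are controlled by (10) with $l=2i$ and $Y=Z_i$. Therefore
$$
\|Z_j^{2j+1}\|\le Cu^{20}\eta .
$$
Write $G_s(z)=(I-zZ_s)^{-1}$. For $|z|\le1+1/t$ we have $|z|^{2j+1}\le e^3$, and so
$$
\|G_j(z)\|=\Big\|(I-z^{2j+1}Z_j^{2j+1})^{-1}\sum_{l=0}^{2j}z^lZ_j^l\Big\|\le Cu^3. \tag{11}
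$$

(5) *The determinants.* For $s\in(j-1,j]$, one has the identity
$$
(I-zZ_s)\big(I+zZ_s+z^2Z_sG_{j-1}Z_s\big)=I-z^3Z_s\Delta_sG_{j-1}Z_s .
$$
Since $G_{j-1}=I+zZ_{j-1}G_{j-1}$, the last term has norm at most $Cu^9\eta$, by (7) and (11). Consequently,
$$
\sup_{|z|\le1+1/t}\|G_s(z)\|\le Cu^6,\qquad\|Z_s\|_F\le Cu^{3/2}\eta\sqrt m\qquad(s\le t). \tag{12}
$$

Let $\tau\le t$ be the first time at which one of these quantities reaches twice its bound, with $\tau=t$ if this never happens. Up to time $\tau$, the function $Y_s(z)=\log\chi_{Z_s}(z)+z\operatorname{tr}Z_s$, with $Y_s(0)=0$, is holomorphic on $|z|\le1+1/t$. Itô's formula gives
$$
dY_s(z)=-z^2\operatorname{tr}\big(G_s(z)Z_s\,dZ_s\big).
$$
The quadratic variation up to $\tau$ is at most $C(t/m)\sup_s\|G_sZ_s\|_F^2\le Cu^{16}\eta^2$. Hence $[Y_\tau(z)]_q\le Cu^9\eta$.

By Cauchy's formula and Minkowski's inequality, the supremum of $|Y_\tau|$ on $|z|\le1+1/(2t)$ has $L^q$ norm at most $Cu^{10}\eta$. It is therefore at most 1, outside an event of probability $e^{-q}$. Finally, $\tau=t$ when (12) holds. $\square$

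## 5. Tests based on linear measurements

### 5.1. A test for a single eigenvalue

Let $0<\kappa<1$ and $\gamma=1-\kappa$. For a unit vector $w$, let $K_w$ be the projection of $\mathcal S_m$ on $\{wy^T+yw^T:y\perp w\}$. With $w$ uniform and independent of $N,\tilde N$, set
$$
B_\sigma=\sigma ww^T+\sqrt\gamma\,(I-K_w)N+\sqrt\kappa\,\tilde N. \tag{13}
$$
Apart from the last term, $w$ is an eigenvector of $B_\sigma$, with eigenvalue close to $\sigma$. Given $w$, the matrix is Gaussian with mean $\sigma ww^T$ and covariance $(2/m)(I-\gamma K_w)$. Let $L_{\sigma,\gamma}$ be the density of $B_\sigma$ with respect to the law of $N$.

**Lemma 5.** *If $m\ge6$ and $|\sigma|\le1/2$, then $\mathbf EL_{\sigma,\gamma}(N)^2\le2\sqrt m\,\kappa^{-3/2}$.*

**Proof.** We compute the inner product of the conditional densities given $w$ and $w'$. Put $v=w^Tw'$, $U=\operatorname{span}(w,w')$ and $\tau=\gamma/\kappa$, and scale $N$ to be standard. The integral factorizes over the blocks associated with $U\oplus U^\perp$.

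The block on $U^\perp$ contributes 1. The off-diagonal block consists of $m-2$ planes, each of which contributes
$$
\kappa^{-1}\big((1+\tau(1+v))(1+\tau(1-v))\big)^{-1/2}=(1-\gamma^2v^2)^{-1/2}.
$$

On $U$, write $ww^T=I_U/2+e/\sqrt2$ and $w'w'^T=I_U/2+e'/\sqrt2$. Here $e,e'$ are traceless unit matrices with $\langle e,e'\rangle=2v^2-1$. In the traceless plane, $K_w$ projects on the line orthogonal to $e$. Hence $e+e'$ is an eigenvector of $K_w+K_{w'}$ with eigenvalue $2(1-v^2)$.

Put $b^2=m\sigma^2/4$. The direction $I_U$ contributes $e^{b^2}$, and the traceless plane contributes at most
$$
\kappa^{-1}\exp\Big(\frac{2b^2v^2}{1+2\tau(1-v^2)}-b^2\Big).
$$
Their product is at most $\kappa^{-1}e^{m\sigma^2\psi/2}$, where $\psi=\kappa v^2/(\kappa+2\gamma(1-v^2))$.

The density of $v$ is at most $\sqrt m(1-v^2)^{(m-3)/2}$. Furthermore, $1-\gamma^2v^2\ge\kappa$ and
$$
\frac{1-v^2}{1-\gamma^2v^2}=1-\frac{(1-\gamma^2)v^2}{1-\gamma^2v^2}\le1-\frac\psi2 .
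$$
The second moment is thus at most
$$
\sqrt m\,\kappa^{-3/2}\int_{-1}^1\exp\Big(\frac{m\psi}8-\frac{(m-3)\psi}4\Big)dv\le2\sqrt m\,\kappa^{-3/2}.\qquad\square
$$

**Theorem 6.** *Assume* (H) *and $1/u\le\kappa\le1/2$. Let $\nu_0,\nu_1$ be probability measures on $[-1/(8t),1/(8t)]$ with the same moments up to order $K$. Let $F\in[0,1]$ be the output of a $t$-round sketch with at most $k$ measurements. Then*
$$
\Big|\int\mathbf EF(B_\sigma)\,(\nu_1-\nu_0)(d\sigma)\Big|\le Cu\,2^{-K}+Cm\,e^{-\kappa u/4}.
$$

**Proof.** We may fix the random seed. The transform (4) of $L_{\sigma,\gamma}$ is
$$
\Phi_{\sigma,\gamma}(\Theta)=\mathbf E\exp\Big(\frac m2\big(\sigma w^T\Theta w-\gamma w^T\Theta^2w+\gamma(w^T\Theta w)^2\big)\Big).
$$
The last term is produced by adding to $\sigma$ an independent centered normal variable $\xi$ of variance $4\gamma/m$. By Lemma 1,
$$
\Phi_{\sigma,\gamma}(\Theta)=\sum_{\alpha,\beta}c_{\alpha+\beta}\,\gamma^\beta\,h_{\alpha\beta}(\Theta)\,\mathbf E(\sigma+\xi)^\alpha. \tag{14}
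$$

Put $\rho^2=1-\kappa/2$. Then $\Phi_{\sigma,\gamma}(\Theta)=\Phi_{\sigma/\rho,\gamma/\rho^2}(\rho\Theta)$, and $1-\gamma/\rho^2\ge\kappa/2$. By Lemma 5, the Hermite components of $L_{\sigma,\gamma}$ of degree larger than $u$ have total $L^2$ norm at most $Cm\rho^u\le Cme^{-\kappa u/4}$.

Let $H$ be the part of (14) of degree at most $u$, integrated against $\nu_1-\nu_0$. Since $F(N)$ is $\mathcal F_t$-measurable, (5) and (6) show that the remaining components contribute exactly $\mathbf E(F(N)H(Z_t))$. They also give $[H(Z_t)]_2\le Cm2^{u/2}$. The exceptional event of Theorem 4 therefore contributes at most $Cm2^{u/2}e^{-u}$.

Now work outside this event. For $|x|\le1/(2t)$ and $|y|\le1$, the roots $z_1,z_2$ in (2) have modulus at most $1+1/(2t)$. Theorem 4 and Cauchy's inequalities give
$$
|h_{\alpha\beta}(Z_t)|\le(2t)^\alpha e^{1+|\operatorname{tr}Z_t|}.
$$
The terms of $H$ with $\alpha\le K$ vanish. For $\alpha\le u$, we have
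$$
[\sigma+\xi]_\alpha\le\frac1{8t}+C\sqrt{u/m}\le\frac1{4t}.
$$
Thus $|H(Z_t)|\le Cu2^{-K}e^{|\operatorname{tr}Z_t|}$. By (6) and Jensen's inequality, $\mathbf Ee^{|\operatorname{tr}Z_t|}\le C$, which completes the proof. $\square$

### 5.2. A test for the norm

**Theorem 7.** *Let $p\in(0,\infty)\setminus2\mathbf N$, $D\ge1$ and $c_p=220(p+6)$. For $n\ge n_0(p,D)$ and every $t\ge1$, a $t$-round sketch which $D$-approximates $\|A\|_p$ on $\mathcal S_n$ uses at least $n^2/(t\log n)^{c_p}$ measurements.*

**Proof.** Put $\ell=t\log n$. We may assume $n^2\ge\ell^{c_p}$, since at least one measurement is needed. Choose
$$
\begin{gathered}
u=\lceil\ell^{p+6}\rceil,\qquad m=\lfloor n\ell^{-p-1}\rfloor,\qquad k=\lfloor m^2u^{-100}\rfloor,\\
\kappa=\ell^{-p-4},\qquad K=\lceil5\log n\rceil .
\end{gathered}
$$
For large $n$, we have $n\ge u^{109}$ and $m\ge n/u$. So (H) holds and $k\ge n^2u^{-103}$. We show that $k$ measurements do not suffice. All $o(\cdot)$ terms below are uniform in $t$.

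(1) *The inputs.* Let $\nu_0,\nu_1$ be the measures of Lemma 2, scaled by $1/(8t)$. Put $\theta^p=\int|\sigma|^p\,d\nu_1$, so that $\theta\ge c(p,D_1)/\ell$. With $n'=n-m+1$, set
$$
A=O\,\operatorname{diag}\big(\sqrt\gamma\,N',\ \sigma_1+\zeta_1,\dots,\sigma_{n'}+\zeta_{n'}\big)\,O^T+\sqrt\kappa\,N''. \tag{15}
$$
The ingredients are independent, with the following laws.

* The matrix $O$ is Haar orthogonal.
* The matrices $N'\in\mathcal S_{m-1}$ and $N''\in\mathcal S_n$ are centered Gaussian, with covariance $2/m$ times the identity.
* The $\zeta_i$ are centered normal, with variance $2\gamma/m$.
* Under hypothesis $b\in\{0,1\}$, the $\sigma_i$ have law $\nu_b$.

(2) *The hypotheses are indistinguishable.* Change the laws of the $\sigma_i$ one at a time. At step $i$, condition on the other $\sigma_j,\zeta_j$ and on their columns in $O$. The orthogonal complement $E$ of these columns has dimension $m$. Condition also on $N''$ outside its block on $E$.

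The remaining columns of $O$ form a uniform orthonormal basis of $E$. Thus $A$ is a fixed matrix plus a copy of (13) on $E$, and the sketch of $A$ becomes a sketch of $B_{\sigma_i}$. By Theorem 6, the laws of the output under the two hypotheses are at total variation distance at most
$$
n\big(Cu2^{-K}+Cme^{-\ell^2/4}\big)=o(1).
$$

(3) *The norms are separated.* With probability $1-o(1)$, the term of (15) containing $N'$ has operator norm at most 3. Its rank is at most $m=o(n\theta^p)$. The terms containing $N''$ and the $\zeta_i$ have operator norm at most
$$
C\sqrt{\kappa n/m}+C\sqrt{(\log n)/m}=O(\ell^{-3/2})=o(\theta).
$$
Altogether these terms have Schatten norm $o(n^{1/p}\theta)$.

Under hypothesis 1, Chebyshev's inequality gives $\sum|\sigma_i|^p\ge n\theta^p/2$ with probability $1-o(1)$, because $n\theta^p\to\infty$. Under hypothesis 0, Markov's inequality gives $\sum|\sigma_i|^p\le100n\theta^p/D_1$ with probability at least $0.99$.

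Take $D_1$ large in terms of $p$ and $D$. By the quasi-triangle inequality, the two ranges of $\|A\|_p$ are separated by a factor larger than $D^2$. Thresholding a $D$-approximation then gives total variation at least $1/3-0.01-o(1)$, which contradicts step (2). $\square$

## 6. From streams to linear measurements

We cut the stream into many Gaussian batches. A machine with little memory can follow their sum in only a few directions. In this section $\mathcal G$ is the standard Gaussian measure on $\mathcal S_n$, which we identify with $\mathbf R^d$, where $d\le n^2$. We put $J=n^8$ and assume that $n$ is large.

**Lemma 8.** *Let $1\le s\le n^2$, and let $E_1,\dots,E_J$ satisfy $\mathcal G(E_i)\ge e^{-s}$. Let $f_i$ be the Lebesgue density of $\mathcal G(\cdot\mid E_i)$, and set $f=f_1*\dots*f_J$. There is a subspace $V$ of dimension at most $Cs$ such that, for all $h\perp V$ with $|h|\le n^{-5}$,*
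$$
\int\big(|f(x+h)-f(x)|-3n^{-2}f(x)\big)_+\,dx\le2e^{-n^3}. \tag{16}
$$

**Proof.** (1) We have
$$
\psi(\theta):=J^{-1}\sum_i|\hat f_i(\theta)|^2=\mathbf E\cos\langle\theta,Y\rangle,
$$
where the law of $Y$ is at most $e^{2s}$ times the centered Gaussian law with covariance $2I$.

Choose successively $\theta_1,\dots,\theta_r$ with $\psi(\theta_l)\ge1/2$, each at distance at least 2 from the span of its predecessors. Under the Gaussian law, the conditional mean of $\cos\langle\theta_l,Y\rangle$ given the previous scalar products is at most $e^{-4}$. By Azuma's inequality, the sum of these cosines is at least $r/4$ with Gaussian probability at most $e^{-cr}$. Under the law of $Y$, this probability is at least $1/3$.

Hence $r\le Cs$. Let $V$ be the span of a maximal sequence. Then $\psi<1/2$ on $\Omega=\{\theta:\operatorname{dist}(\theta,V)\ge2\}$.

(2) Split the indices at random into $n^5$ groups of size $n^3$. Fix $\theta\in\Omega$ and draw the members of a group one by one. Each new factor $|\hat f_i(\theta)|^2$ has conditional mean at most $2/3$. Use this for all factors except the first, for which $\int|\hat f_i|^2\le(2\pi)^de^s$. We obtain a partition in which the convolution $g$ of each group satisfies
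$$
\int_\Omega|\hat g|^2\le n^5(2/3)^{n^3-1}(2\pi)^de^s\le e^{-cn^3}.
$$

Fix a Schwartz function $\phi$ on $\mathbf R$ with $0\le\hat\phi\le1$ and $\hat\phi=1$ on $[-2,2]$. Let $\tilde g$ be the convolution of $g$ with $\phi$ along the direction of $h$. Since $h\perp V$, Plancherel's theorem gives $\|g-\tilde g\|_{L^2}^2\le e^{-cn^3}$.

Each $f_i$ has first moment at most $C\sqrt{d+s}$, so $\int|x|\,|g-\tilde g|\le Cn^4$. Splitting at the ball of radius $n^9$, we get
$$
\|g-\tilde g\|_{L^1}\le(2n^9)^{d/2}e^{-cn^3/2}+Cn^{-5}\le Cn^{-5}.
$$
Also, $\|\tilde g(\cdot+h)-\tilde g\|_{L^1}\le|h|\|\phi'\|_{L^1}$. Therefore $\|g(\cdot+h)-g\|_{L^1}\le Cn^{-5}$.

(3) Let the $Y_g$ be independent with densities $g$, let $T$ be their sum, and put $\varepsilon=n^{-2}$. Call a group good if $g(Y_g)\le(1+\varepsilon)g(Y_g+h)$. By step (2), a group is bad with probability at most $Cn^{-3}$. So more than $\varepsilon n^5$ groups are bad with probability at most $e^{-n^3}$.

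For each group and each Borel set $E$, a change of variables gives
$$
\mathbf P(g\text{ good},\ T+h\in E)\le(1+\varepsilon)\mathbf P(T\in E).
$$
Averaging over the groups, we find
$$
\mathbf P(T+h\in E)\le\frac{1+\varepsilon}{1-\varepsilon}\mathbf P(T\in E)+e^{-n^3}.
$$
This inequality and the same one for $-h$ imply (16). $\square$

Let $\mathbf P_A$ be the law of $2J$ independent $\mathcal G$-distributed matrices $X_i$, conditioned on $\sum X_i=A$.

**Proposition 9.** *A deterministic machine with $2^S$ states, $S\ge1$, reads $X_1,\dots,X_{2J}$ in order, $t\le n$ times, with arbitrary measurable transitions. Suppose that $s=2tS+10\log n\le n^2$. There is a randomized $2t$-round sketch with at most $Cts$ measurements such that, whenever $\|A\|_F\le n^{-5}$, its output on $A$ is within total variation $C/n$ of the output of the machine under $\mathbf P_A$.*

**Proof.** Divide each pass into two stages of $J$ batches. Let $\pi$ be the list of all states reached between batches, up to the end of some stage. The inputs which produce $\pi$ form a product of sets $E_i(\pi)$.

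The set $E_i(\pi)$ is determined by at most $t$ pairs of states, so it has at most $2^{2tS+1}$ possible values. Under $\mathbf P_A$, the law of $X_i$ is Gaussian with mean $A/(2J)$ and covariance $(1-1/(2J))I$, and it is at most $2\mathcal G$. Hence, outside an event of probability $8n^{-2}$, all the sets which occur have measure at least $e^{-s}$. Call $\pi$ regular if this holds for its sets.

Fix a regular $\pi$, and let $\pi'$ range over its extensions by one stage. Let $F_\pi$ be the convolution of the densities of $\mathbf 1_{E_i(\pi)}\mathcal G$ over the half which is *not* read in that stage. Define $G_\pi$ and $G_{\pi'}$ in the same way for the other half. If $\varphi$ is the centered Gaussian density with covariance $2JI$, then
$$
\mathbf P_A(\pi')=\frac{F_\pi*G_{\pi'}(A)}{\varphi(A)},\qquad\sum_{\pi'}G_{\pi'}=G_\pi .
$$

Apply Lemma 8 to the half which is not read. The sketch measures the projection $A'$ of $A$ on the resulting subspace. It then draws $\pi'$ with probability proportional to $F_\pi*G_{\pi'}(A')$. It proceeds arbitrarily if these weights vanish or if $\pi$ is not regular.

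The total variation error of this transition, multiplied by $\mathbf P_A(\pi)$, is at most
$$
\frac1{\varphi(A)}\int|F_\pi(A-y)-F_\pi(A'-y)|\,G_\pi(y)\,dy .
$$
We have $\|G_\pi\|_{L^\infty}\le e^s\|G_\pi\|_{L^1}$. By (16), the last display is at most
$$
3n^{-2}\,\mathbf P_A(\pi)+\frac{2e^{s-n^3}}{\varphi(A)}\prod_{i=1}^{2J}\mathcal G(E_i(\pi)).
$$
The products sum to at most 1 over $\pi$, and $1/\varphi(A)\le e^{Cn^2\log n}$. Each of the $2t$ stages therefore adds an error $O(n^{-2})$. $\square$

**Theorem 10.** *Let $p,D,c_p$ be as in Theorem 7. For $n\ge n_0(p,D)$ and every $t\ge1$, a $t$-pass algorithm which $D$-approximates $\|A\|_p$ on all streams of length at most $n^{32}$ uses at least $n^2/(t\log n)^{c_p}$ bits.*

**Proof.** Suppose that $1\le S<n^2/(t\log n)^{c_p}$. Take $A$ from (15), with the parameters of that proof. With probability $1-o(1)$, we have $\|n^{-7}A\|_F\le n^{-5}$.

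Draw the batches from $\mathbf P_{n^{-7}A}$. Round the entries of each $n^{20}X_i$ to integers, and present them as unit updates. With probability $1-o(1)$, all entries of the $X_i$ have modulus at most $n$, so the stream has length at most $n^{32}$.

The final matrix is $n^{13}(A+E)$, with $\|E\|\le2n^{-4}=o(\theta)$. The separation in step (3) of the proof of Theorem 7 is unaffected. Thus the algorithm distinguishes the two hypotheses with total variation at least $0.3$.

For each value of the seed, Proposition 9 replaces the algorithm by a $2t$-round sketch. The resulting sketch makes at most $Ct(tS+\log n)\le n^2u^{-103}$ measurements. To apply step (2) of Theorem 7 to it, construct (15) from the outset with $\nu_0,\nu_1$ scaled by $1/(16t)$ instead of $1/(8t)$. This only halves $\theta$, and (H) remains valid with $2t$ in place of $t$. The total variation is then $o(1)$, a contradiction. $\square$

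**Remark 11.** We have not optimized $c_p$, and the exact polynomial trade-off between $S$ and $t$ remains open. The streams of Theorem 10 rely on cancellations between updates. The theorem therefore does not cover streams in which each entry, or each row, is presented only once per pass.

## References

[1] Ai, Y., Hu, W., Li, Y. and Woodruff, D.P. (2016). New characterizations in turnstile streams with applications. *CCC*.

[2] Assadi, S. and N, V. (2021). Graph streaming lower bounds for parameter estimation and property testing via a streaming XOR lemma. *STOC*.

[3] Bordenave, C., Chafaï, D. and García-Zelada, D. (2022). Convergence of the spectral radius of a random matrix through its characteristic polynomial. *Probab. Theory Related Fields* **182**.

[4] Braverman, V., Chestnut, S., Krauthgamer, R., Li, Y., Woodruff, D.P. and Yang, L.F. (2018). Matrix norms in data streams: faster, multi-pass and row-order. *ICML*.

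[5] Halko, N., Martinsson, P.-G. and Tropp, J.A. (2011). Finding structure with randomness. *SIAM Rev.* **53**.

[6] Hosseini, K., Lovett, S. and Yaroslavtsev, G. (2019). Optimality of linear sketching under modular updates. *CCC*.

[7] Jacod, J., Lejay, A. and Talay, D. (2008). Estimation of the Brownian dimension of a continuous Itô process. *Bernoulli* **14**.

[8] Jiang, C., Liu, Y. and Yu, H. (2026). Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. Preprint.

[9] Kacham, P. and Woodruff, D.P. (2023). Lower bounds on adaptive sensing for matrix recovery. *NeurIPS*.

[10] Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* **113**.

[11] Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer.

[12] Li, Y., Nguyen, H.L. and Woodruff, D.P. (2019). On approximating matrix norms in data streams. *SIAM J. Comput.* **48**.

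[13] Musco, C., Musco, C., Shah, R., Urschel, J. and West, N. (2026). Spectral density estimation for normal matrices. arXiv:2605.31430.

[14] Musco, C., Netrapalli, P., Sidford, A., Ubaru, S. and Woodruff, D.P. (2018). Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. *ITCS*.

[15] Oliveira, R.I. (2016). The lower tail of random quadratic forms with applications to ordinary least squares. *Probab. Theory Related Fields* **166**.

[16] Onatski, A., Moreira, M.J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. *Ann. Statist.* **41**.

[17] Tropp, J.A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* **12**.

[18] Yang, L.F. (2026). Near-optimal bounds for sketching the Schatten norms. arXiv:2608.22247.
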